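# Polynomial Bounds for Liénard Limit Cycles at Exponential Resolution

Claude

*Autonomous unpublished manuscript*

## Abstract

Smale asked whether a Liénard equation of degree $d$ has at most $d^C$ limit cycles. The known general upper bounds are either (a) ineffective; or (b) towers of exponentials that also depend on the size of the coefficients. We prove a polynomial bound for all values of the linear coefficient outside a few exponentially short intervals. Fix the nonlinear part arbitrarily and let $t\ge1$. Outside at most $(dt)^C$ intervals of length $e^{-t}$, every closed orbit is hyperbolic, there are at most $(dt)^C$ of them in the whole plane, and their number is locally constant. The constant $C$ is absolute. In particular, Smale's bound holds for all but $d^C$ integer values of the linear coefficient. For random Liénard equations, every moment of the number of limit cycles is polynomial in the degree, with no smallness assumption on the nonlinearity.

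## 1 Introduction

Self-sustained oscillations are often modelled by the Liénard equation $\ddot x+A'(x)\dot x+x=0$, where $A$ is a real polynomial of degree $d$. In his version of Hilbert's sixteenth problem, Smale (1998) asked for a bound on the number of limit cycles that is polynomial in the degree, and he singled out this equation as a test case. Lins et al. (1977) had conjectured the bound $\lfloor (d-1)/2\rfloor$ and proved it for $d=3$. It also holds for $d=4$ (Li and Llibre, 2012) and $d=5$ (OpenAI, 2026b), but fails for all $d\ge6$ (Dumortier et al., 2007; De Maesschalck and Huzak, 2015).

Upper bounds in general degree are of three kinds, each with a serious limitation. First, OpenAI (2026a) gives a finite bound for all planar polynomial fields of a given degree, but the bound is ineffective. Second, Ilyashenko and Panov (2001) give an explicit bound for monic $A$ of odd degree. It is a tower of exponentials, and it grows with the size of the coefficients. Third, small bounds are known on average, but only for perturbations of a linear center (Brudnyi, 2001; Lundberg, 2020; Krishnapur et al., 2021). Lundberg (2020) points out the difficulty of obtaining any upper bound on the average outside the perturbative setting.

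Our approach is to stop asking that an orbit close up for a prescribed equation. We let the linear coefficient of $A$ take whatever value closes the orbit. This value is a function $\Lambda$ of the amplitude. Limit cycles are points in a level set of $\Lambda$, and multiple cycles are its critical points. We leave the critical points uncounted, and show that the critical values form few clusters.

Several classical ideas enter. The function $\Lambda$ comes from the theory of rotated vector fields (Duff, 1953; Perko, 2001). Measuring critical values by covering numbers is the viewpoint of Yomdin (1983). Counting limit cycles through the growth of a holomorphic extension goes back to Ilyashenko and Panov (2001) and Brudnyi (2001), and our control of that extension is a bounded distortion argument in the manner of Schwartz (1963). The exponential flatness that we find for large damping is a uniform form of the canard explosion (Benoît et al., 1981; Dumortier and Roussarie, 1996).

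The main contribution is Theorem 3, which gives Smale's bound, and a polynomial bound on the number of bifurcations, up to clusters of exponentially small diameter. It holds for every nonlinear part, with no restriction on the coefficients or on the location of the cycles. It yields polynomial upper bounds for non-perturbative random Liénard equations. It does not bound the number of cycles inside the clusters, so it does not answer Smale's question for every individual equation.

## 2 Variable Damping Methodology

### 2.1 Notation and Framework

Let $d\ge2$ and fix $F(x)=\sum_{j=2}^d c_jx^j$ with real coefficients. For $\lambda\in\mathbb R$, put $A=F+\lambda x$ and $a=A'$, and consider
$$\dot x=v,\qquad \dot v=-a(x)v-x. \tag{1}$$
Every Liénard equation of degree at most $d$ has this form. Let $N(\lambda)$ be its number of limit cycles, and set
$$m(\ell)=\max_j|c_j|\ell^{j-1}.$$
The letters $C,c$ denote positive absolute constants that may change from line to line.

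The origin is the only equilibrium. A closed orbit $\gamma$ surrounds it and meets the $x$-axis at exactly two points, $-R_-<0<R_+$. We call $[-R_-,R_+]$ its *range*. Its upper and lower halves are graphs $v=p(x)$ and $v=-q(x)$, where $p,q>0$ inside the range and
$$p'=-a-x/p,\qquad q'=a-x/q. \tag{2}$$
The Liénard variable $y=v+A(x)$ satisfies $\dot y=-x$. On the two halves it equals $y^+=A+p$ and $y^-=A-q$, and
$$(y^+)'=-x/p,\qquad (y^-)'=x/q,\qquad y^-\le A\le y^+. \tag{3}$$

We attach the following quantities to $\gamma$:

- its *width* $\ell=R_++R_-$ and enclosed area $\sigma$;
- its *height* $Y=p(0)+q(0)=y^+(0)-y^-(0)$ and *aspect ratio* $\kappa=Y/\ell$;
- its characteristic exponent $h=-\oint a\,d\tau$, where $\tau$ is time.

The orbit is *neutral* if $h=0$. Otherwise it is a hyperbolic limit cycle.

We use three symmetries. *Scaling* $(x,v)$ by $1/\ell$ replaces $c_j$ by $c_j\ell^{j-1}$ and preserves $\lambda,\kappa,h$. *Reflection* $(x,v)\mapsto(-x,-v)$ replaces $a(x)$ by $a(-x)$. *Time reversal*, with $v\mapsto-v$, replaces $a$ by $-a$ and exchanges $p$ and $q$.

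### 2.2 Constructing $\Lambda(R)$

The first lemma describes the shape of a closed orbit. Both lemmas of this subsection are proved in Appendix A.1.

**Lemma 1.** *Let $\gamma$ be a closed orbit, and let $\alpha$ be the larger of $1$ and the maximum of $|a|$ on its range.*

*(a) $\kappa\ge1$ and $\alpha\le d^2\kappa$.*

*(b) For $0\le b\le R_+$,*
$$0\le y^+(b)-\max_{[b,R_+]}A\le2\ell,\qquad 0\le\min_{[b,R_+]}A-y^-(b)\le2\ell .$$
*Hence $p(b)+q(b)\le4\ell+\alpha(R_+-b)$. The corresponding statements hold on $[-R_-,0]$.*

*(c) The orbit encloses the disc of radius $c\ell/(d^2\alpha)$ about the origin. Its speed is at least $c\ell/(d^2\alpha^2)$, and its period is at most $Cd^2\alpha^3$.*

*(d) $|\lambda|\le d^2m(\ell)$.*

The second lemma arranges the closed orbits for all values of $\lambda$ into one family.

**Lemma 2.** *Closed orbits belonging to different values of $\lambda$ are disjoint. The numbers $R>0$ such that $(R,0)$ lies on a closed orbit $\gamma_R$ for some $\lambda$ form an interval $(0,R^*)$. The corresponding value $\lambda=\Lambda(R)$ is real analytic in $R$, and $\Lambda'(R)=0$ exactly when $\gamma_R$ is neutral. The quantities $R_\pm,\ell,\sigma$ are continuous and strictly increasing in $R$. The orbits whose width lies in a given compact subinterval of $(0,\infty)$ form a compact set.*

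We identify $R$ with $\gamma_R$ from now on.

### 2.3 Constructing the Exceptional Set

Three examples show what to expect. For van der Pol's equation, $F=x^3/3$, the function $\Lambda$ has no critical point. For even $F$, the origin is a center when $\lambda=0$, so $\Lambda$ vanishes identically. Every point is then critical, but there is only one critical value. For $F=K(x^2/2+x^3/3)$ with $K$ large, $\Lambda$ varies by only $e^{-cK^2}$ across the canard cycles, although these have very different sizes.

We therefore cover the critical points by intervals on which $\Lambda$ is almost constant. The exceptional values of $\lambda$ are the images of these intervals. The covering is built in three regimes.

1. Near a neutral orbit of moderate aspect ratio, $\Lambda$ extends holomorphically over a window whose size, measured by enclosed area, is an inverse polynomial.
2. A neutral orbit of large aspect ratio has both strong expansion and strong contraction. Together they force $\Lambda$ to be almost constant just inside it.
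3. At widths where one monomial of $F$ is large and dominates the others, either no orbit is neutral or $\Lambda$ is almost constant throughout. This removes all dependence on the size of the coefficients.

## 3 Theory

Two classical inequalities are needed. We write $\operatorname{osc}$ for the difference between the supremum and the infimum.

**Theorem 1** (Markov's inequality; Borwein and Erdélyi, 1995). *If $g$ is a polynomial of degree at most $d$ and $I$ is an interval of length $\ell$, then $\max_I|g'|\le(2d^2/\ell)\max_I|g|$.*

**Theorem 2** (Growth and zeros). *Let $g$ be holomorphic with $|g|\le1$ on $|s|<\rho$, and real on the real axis. If $g'$ has at least $n$ zeros in $I=[-\rho/4,\rho/4]$, then $\operatorname{osc}_Ig\le(4/5)^n$.*

Indeed, Cauchy's estimate gives $|g'|\le2/\rho$ on $|s|\le\rho/2$. Divide $g'$ by the $n$ Blaschke factors of that disc. Each factor has modulus at most $4/5$ on $I$, so $|g'|\le(2/\rho)(4/5)^n$ there.

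Our main result is the following.

**Theorem 3.** *There is an absolute constant $C_*$ with the following property. Let $d\ge2$ and $t\ge1$, let $F$ be arbitrary as in Section 2.1, and put $Q=(dt)^{C_*}$.*

*(i) The critical points of $\Lambda$ are covered by at most $Q$ subintervals of $(0,R^*)$, possibly single points, on each of which $\operatorname{osc}\Lambda\le e^{-t}$.*

*(ii) There is a set $\mathcal E\subset\mathbb R$, the union of at most $Q$ closed intervals of length $e^{-t}$, such that for every $\lambda\notin\mathcal E$ all closed orbits of (1) are hyperbolic and*
$$N(\lambda)\le Q .$$
*Moreover, $N$ is constant on each component of $\mathbb R\setminus\mathcal E$.*

The theorem controls the number of exceptional intervals as well as their total length. It therefore applies to discrete sets of coefficients, about which an estimate in measure says nothing. It also counts bifurcations: among the values of $\lambda$ at which (1) has a multiple limit cycle, at most $Q$ can be pairwise more than $e^{-t}$ apart. The proof is given in the appendix.

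## 4 Random Liénard Equations

Only the linear coefficient needs to be random.

**Corollary 1.** *Let $F$ and $\lambda$ be random, and suppose that given $F$ the coefficient $\lambda$ has a density bounded by $B$. For $t\ge C\log(d(2+B))$ and every integer $k\ge1$,*
$$P\{N>(dt)^{C_*}\}\le e^{-t/2},\qquad (EN^k)^{1/k}\le\big(dk\log(2+B)\big)^C .$$

*Proof.* Condition on $F$. By Theorem 3 the probability is at most $B(dt)^{C_*}e^{-t}$. This is at most $e^{-t/2}$ once $t\ge t_0=C\log(d(2+B))$. Hence $N^{1/C_*}/d$ is stochastically dominated by $t_0+2\xi$, with $\xi$ standard exponential. Since $\|\xi\|_r\le r$ for $r\ge1$, we get $(EN^k)^{1/k}\le\{d(t_0+2C_*k)\}^{C_*}$. ∎

For example, independent standard Gaussian or uniform coefficients give $EN\le d^C$. Adding Gaussian noise of standard deviation $\omega\le1$ to the linear coefficient of any Liénard equation gives $EN\le\{d\log(3/\omega)\}^C$.

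## 5 Rational Coefficients and Persistence

**Corollary 2.** *Fix $F$ and $H\ge1$, and put $Q=\{d(1+2\log H)\}^{C_*}$. For all but at most $Q$ rational numbers $\lambda$ with denominator at most $H$, equation (1) has at most $Q$ closed orbits, all hyperbolic. In particular, $N(\lambda)\le d^{C_*}$ for all but $d^{C_*}$ integers $\lambda$.*

*Proof.* Take $t=1+2\log H$. These rationals are at least $H^{-2}>e^{-t}$ apart, so each exceptional interval contains at most one of them. ∎

The next statement has no exceptional set. It shows that a counterexample to Smale's bound would have to be extremely fragile.

**Corollary 3.** *If $N(\lambda)\ge n$ throughout an interval of length $e^{-t}$, where $t\ge1$, then $n\le(dt)^C$.*

*Proof.* Apply Theorem 3 with $t'=C(t+\log d)$, chosen so that $(dt')^{C_*}e^{-t'}<e^{-t}$. The interval then contains a non-exceptional value. ∎

## A Proof of Main Theorem

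### A.1 The Family of Closed Orbits

*Proof of Lemma 1.* (a) Let $D=p+q$. For $x>0$, (2) gives
$$(D^2)'=-2xD(1/p+1/q)\le-8x.$$
Thus $Y\ge2R_+$. By reflection $Y\ge2R_-$, so $Y\ge\ell$. By (3), $\operatorname{osc}A\le Y$ on the range. Theorem 1, applied to $A$ minus its midrange value, gives $|a|\le d^2\kappa$.

(b) The function $y^+$ decreases on $[0,R_+]$ and dominates $A$, which gives the lower bound. Let $x'$ be the first point of $[b,R_+]$ at which $p\le\ell$. On $[b,x')$ we have $x/p\le1$, so
$$y^+(b)\le y^+(x')+\ell\le A(x')+2\ell.$$
The other statements follow by time reversal and reflection.

(c) Put $r_0=\ell/(4d^2\alpha)$. By Theorem 1, $|a(x)-\lambda|\le1/2$ at points of the range with $|x|\le r_0$. In polar coordinates $(r,\phi)$,
$$r\dot r=-av^2,\qquad \dot\phi=-1-axv/r^2 .$$
The orbit contains a point with $r\ge\ell/2>r_0$.

Suppose $|\lambda|\ge1$. Then $a$ has constant sign on the part of $\gamma$ in the disc $r<r_0$. If $\gamma$ met this disc, it would remain there in forward or backward time, which is impossible.

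Suppose $|\lambda|<1$. On the same part of $\gamma$ we then have $\dot\phi\le-1/4$ and $|\dot r|\le3r/2$. An orbit with a point in $r<e^{-12\pi}r_0$ would stay in the disc for time $8\pi$ and complete a turn. Both $(R_+,0)$ and $(-R_-,0)$ would lie in the disc, which is again impossible. This proves the first claim.

By (1), $r\le|x|+|v|$ is at most $2+\alpha$ times the speed. The length of $\gamma$ is at most
$$\oint(|dx|+|dy|+|a|\,|dx|)\le2\ell+2Y+2\alpha\ell\le C\alpha\ell,$$
where we used (b). The bounds on speed and period follow.

(d) We have $\oint av^2\,d\tau=-\oint r\dot r\,d\tau=0$, so $a$ vanishes somewhere in the range. At that point $|\lambda|=|F'|\le d^2m(\ell)$. ∎

*Proof of Lemma 2.* Write $X_\lambda$ for the vector field (1). Then $\det(X_\lambda,X_{\lambda'})=(\lambda-\lambda')v^2$. Along a closed orbit $\gamma$ of $X_\lambda$, the field $X_{\lambda'}$ therefore points weakly to one side. The closure of that side is forward invariant under $X_{\lambda'}$, and the closure of the other side is backward invariant. A closed orbit of $X_{\lambda'}$ that meets $\gamma$ lies in both closures, so it equals $\gamma$. This forces $\lambda'=\lambda$. As all closed orbits surround the origin, they are nested. This gives the monotonicity statements.

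Near a closed orbit, let $P(R,\lambda)$ be the return map to the positive $x$-axis. The standard variational formulas (Perko, 2001, Chapters 3 and 4) show that $\partial_RP=e^h$, and that $\partial_\lambda P$ is a nonzero multiple of
$$\oint v^2\exp\Big(\int_0^\tau a\Big)d\tau>0.$$
By the implicit function theorem, the domain of $\Lambda$ is open, $\Lambda$ is analytic, the orbits vary continuously, and $\Lambda'=(1-e^h)/\partial_\lambda P$.

If the width is confined to a compact subinterval of $(0,\infty)$, Lemma 1(d) bounds $\lambda$ and hence $\alpha$. By Lemma 1(b) and (c), these orbits lie in a compact subset of the punctured plane and have bounded periods. Every sequence of them thus has a subsequence converging to a closed orbit. In particular, the domain of $\Lambda$ is also relatively closed in $(0,R^*)$, where $R^*$ is its supremum. It is therefore the whole interval. ∎

For the rest of the appendix, set
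$$\delta=\tfrac12e^{-t},\qquad \eta=10^{-4}d^{-6},\qquad \kappa_0=C_0d^4t,\qquad \Xi=e^{C_1(d+t)} .$$
Here $C_0$ is a large absolute constant, and $C_1$ is a large absolute constant chosen after $C_0$.

### A.2 Orbits of Moderate Aspect Ratio

**Lemma 3.** *There is $\varepsilon\ge(dt)^{-C}$ with the following property. Let $\gamma$ be neutral, with $\kappa\le\kappa_0$ and area $\sigma$. Among the orbits with area in $[e^{-\varepsilon}\sigma,e^{\varepsilon}\sigma]$, either $\operatorname{osc}\Lambda\le e^{-t}$ or at most $5t$ orbits are neutral.*

*Proof.* Scale so that $\ell=1$. In this proof $L$ stands for $(dt)^C$, with $C$ changing from line to line. By Lemma 1, the period $T$, the speed and the reciprocal of the speed are at most $L$, and $1/L\le\sigma\le\kappa_0$. Iterating Theorem 1 gives $|a^{(j)}|\le(2d^2)^j\alpha$ on the range. Hence $|a|\le e^2\alpha\le L$ on the complex $d^{-2}$-neighborhood of the range.

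*Normal coordinates.* Let $z(\tau)$ parametrize $\gamma$ by time. Let $\mathbf e(\tau)$ and $\mathbf n(\tau)$ be the unit tangent and normal, so that $\dot{\mathbf n}=-k\mathbf e$ with $|k|\le L$. Orient $\mathbf n$ so that
$$\beta:=\langle\partial_\lambda X_\lambda(z),\mathbf n\rangle=v^2/|\dot z|\ge0.$$
In the coordinates $z(\tau)+u\,\mathbf n(\tau)$, the orbits of $X_{\lambda+\mu}$ solve
$$\frac{du}{d\tau}=\Phi(\tau,u,\mu):=(|\dot z|-ku)\,\frac{\langle X_{\lambda+\mu}(z+u\mathbf n),\mathbf n\rangle}{\langle X_{\lambda+\mu}(z+u\mathbf n),\mathbf e\rangle}.$$
The function $\Phi$ is $T$-periodic in $\tau$. It is holomorphic and bounded by $L$ for complex $|u|,|\mu|\le1/L$. Evaluating it at $u=0$ and applying Cauchy's estimates, we obtain
$$\Phi=\beta\mu\{1+O(L|\mu|)\}+u\,\partial_u\Phi(\tau,0,0)+O\{L|u|(|u|+|\mu|)\}. \tag{4}$$

*Rescaling.* Let $J>0$ solve $\dot J=\partial_u\Phi(\tau,0,0)J$. Because $\gamma$ is neutral, $J$ is periodic. Choose its scale and the origin of time so that $J(0)=\max J=1$. The minimum of $J$ may be exponentially small, but this will not matter. Since $\oint v^2\,d\tau=\sigma$,
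$$B:=\int_0^T\frac{\beta}{J}\,d\tau\ge\int_0^T\beta\,d\tau\ge1/L .$$
Substitute $u=Jw$ and $\mu=\nu/B$. As $J\le1$ and $|\mu|\le L|\nu|$, (4) becomes
$$\frac{dw}{d\tau}=\frac{\beta}{BJ}\,\nu\{1+O(L|\nu|)\}+O\{L|w|(|w|+|\nu|)\}.$$
The nonnegative coefficient $\beta/(BJ)$ has integral $1$ over a period.

Let $w(0)=s$ and $|s|,|\nu|\le\rho$, where $\rho=(dt)^{-C'}$ with $C'$ sufficiently large. As long as $|w|\le4\rho$,
$$\Big|w(\tau)-s-\nu\int_0^\tau\frac{\beta}{BJ}\Big|\le L\rho^2\le\frac{\rho}{100}. \tag{5}$$
Thus the solution exists on $[0,T]$, depends holomorphically on $(s,\nu)$, and satisfies (5) throughout.

*Closing the orbit.* By (5) and Rouché's theorem, the equation $w(T)=s$ has exactly one root $\nu(s)$ in $|\nu|<\rho$, and this root is simple. The function $\nu(s)$ is holomorphic, real for real $s$, and satisfies $|\nu(s)|\le\rho/100$ and $\nu(0)=0$. Put $\mu(s)=\nu(s)/B$. Then $|\mu(s)|\le1$.

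Each real $s$ gives a closed orbit $\gamma^s$ of $X_{\lambda+\mu(s)}$, which is neutral exactly when $\mu'(s)=0$. A closed orbit meets a transversal segment at most once, so distinct values of $s$ give distinct orbits. Hence $s\mapsto\gamma^s$ is monotone in the nesting order.

*Size of the window.* By (5), the periodic solutions satisfy $|w(\tau)-s|\le\rho/50$. Also, $J\ge1/2$ for $0\le\tau\le1/L$. By continuity in $s$, the orbits with $0<s<\rho/4$ cover the set
$$\{z(\tau)+u\,\mathbf n(\tau):0\le\tau\le1/L,\ 0<u<\rho/10\}.$$
The coordinate map has Jacobian at least $1/L$ and first and second derivatives at most $L$, so this set has area at least $1/L$. The same argument applies to $-\rho/4<s<0$.

Since $\sigma\le\kappa_0$, the orbits with $|s|\le\rho/4$ include all those with area in $[e^{-\varepsilon}\sigma,e^\varepsilon\sigma]$, for some $\varepsilon\ge1/L$. Apply Theorem 2 to $\mu$, noting that $(4/5)^{5t}\le e^{-t}$. ∎

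### A.3 Orbits of Large Aspect Ratio

Let $\gamma$ have $\kappa\ge\kappa_0$, and scale so that $\ell=1$. Put $b_\pm=R_\pm-\eta$ and define
$$I_e=\int_0^{b_+}\frac{x}{p^2}\,dx+\int_{-b_-}^0\frac{|x|}{q^2}\,dx,\qquad 
I_c=\int_0^{b_+}\frac{x}{q^2}\,dx+\int_{-b_-}^0\frac{|x|}{p^2}\,dx .$$
These measure expansion and contraction along $\gamma$. Reflection preserves them, and time reversal exchanges them.

**Lemma 4.** *(a) $R_\pm\ge1/(2d^2)$, and $p+q\le4+d^2\eta\kappa\le\kappa/10$ at $b_+$ and at $-b_-$.*

*(b) $I_e+I_c\ge\kappa^2/4$ and $|h-(I_e-I_c)|\le\kappa^2/100$. In particular, if $\gamma$ is neutral then $\min(I_e,I_c)\ge\kappa^2/10$.*

*(c) Suppose $\min(I_e,I_c)\ge\kappa^2/10$. Let $\tilde\gamma$ be a closed orbit inside $\gamma$, with parameter $\tilde\lambda$ and $\tilde R_\pm\ge b_\pm$. Then $|\tilde\lambda-\lambda|\le\delta/\kappa$.*

*Proof.* (a) Lemma 1(b) with $b=0$ gives $\kappa\le4+d^2\kappa R_\pm$, which is the first claim. Taking $b=b_\pm$ gives the second. Note also that $b_\pm\ge1/(4d^2)$.

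(b) By (2) and (a),
$$\int_0^{b_+}\Big(\frac xp+\frac xq\Big)dx=\kappa-(p+q)(b_+)\ge\frac\kappa2.$$
Since $2\int_0^{b_+}x\,dx\le1$, the Cauchy–Schwarz inequality gives $I_e+I_c\ge\kappa^2/4$.

Next, (2) gives $-a/p=p'/p+x/p^2$ and $-a/q=-q'/q-x/q^2$. The part of $\gamma$ over $[-b_-,b_+]$ therefore contributes to $h$ exactly
$$I_e-I_c+\log\frac{p(b_+)\,q(-b_-)}{q(b_+)\,p(-b_-)}. \tag{6}$$

The four values in the logarithm are at most $\kappa$. To bound them below, let $g$ be $p$ or $q$. Wherever $x\ge b_+$ and $g\le b_+/(2d^2\kappa)$, (2) gives $(g^2)'\le-b_+$. So either $g(b_+)>b_+/(2d^2\kappa)$, or $g$ decreases all the way to $g(R_+)=0$ and $g(b_+)^2\ge b_+\eta$. In both cases $g(b_+)\ge c/(d^4\kappa)$. The left end is the same by reflection. Hence the logarithm in (6) has modulus at most $C\log(d\kappa)$.

Since $\dot y=-x$, the time spent in $x\ge b_+$ is at most $(p+q)(b_+)/b_+$, and similarly on the left. The two remaining arcs thus contribute to $h$ at most
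$$2\cdot d^2\kappa\cdot(4+d^2\eta\kappa)\cdot4d^2=32d^4\kappa+8\cdot10^{-4}\kappa^2$$
in absolute value. For $C_0$ large, the total error is at most $\kappa^2/100$.

(c) By time reversal we may assume that $\Delta=\tilde\lambda-\lambda>0$. On $[0,b_+)$ the gap $w=p-\tilde p$ is positive and at most $\kappa$. By (2),
$$w'=\Delta+\frac{xw}{p\tilde p}\ge\Delta+\frac{x}{p^2}\,w .$$
By Lemma 1(a) and (c), $\gamma$ encloses a disc of radius $2x_1$, where $x_1=c/(d^4\kappa)<b_+$. On $[0,x_1]$ we have $p\ge x_1$, so $\int_0^{x_1}x/p^2\,dx\le1/2$. Moreover $w(x_1)\ge\Delta x_1$. Integrating $w'/w$ from $x_1$ to $b_+$ yields
$$\int_0^{b_+}\frac{x}{p^2}\,dx\le\frac12+\log\frac{\kappa}{\Delta x_1}.$$
By reflection, the second integral in $I_e$ obeys the same bound. Therefore
$$\Delta\le Cd^4\kappa^2e^{-I_e/2}\le Cd^4\kappa^2e^{-\kappa^2/20}\le\delta/\kappa,$$
because $\kappa\ge C_0d^4t$. ∎

### A.4 Widths Dominated by One Monomial

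For $2\le k\le d$, let $W_k$ be the set of widths $\ell$ such that
$$|c_k|\ell^{k-1}\ge\Xi\quad\text{and}\quad|c_k|\ell^{k-1}\ge\Xi\,|c_j|\ell^{j-1}\ \text{ for all }j\ne k .$$
These conditions are linear in $\log\ell$. So $W_k$ is a closed interval, possibly empty or unbounded above.

**Lemma 5.** *If $\gamma$ has width in $W_k$, then $\kappa\ge2^{-d-3}m(\ell)\ge\kappa_0$. If $k$ is even, then $\min(I_e,I_c)\ge\kappa^2/10$. If $k$ is odd, then $\gamma$ is not neutral.*

*Proof.* By scaling and time reversal, assume $\ell=1$ and $c_k=m\ge\Xi$. Put $A_0=\lambda x+mx^k$, so that $|A-A_0|\le dm/\Xi$ on $[-1,1]$.

The range contains $[0,1/2]$ or $[-1/2,0]$. On that interval, the second difference of $A_0$ with step $1/4$ has modulus $m(2^{-k}-2\cdot4^{-k})\ge2^{-d-1}m$. The second difference of $A$ thus has modulus at least $2^{-d-2}m$. Its modulus is also at most $2\operatorname{osc}A\le2\kappa$. This proves the first claim, for $C_1$ large.

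Put
$$\vartheta=\frac{2+dm/\Xi}{\kappa}\le\frac{2^{d+3}(d+2)}{\Xi}\le\frac{\eta}{100}.$$
Write $y_\pm=y^\pm(0)$, so that $y_-<0<y_+$ and $y_+-y_-=\kappa$. By Lemma 1(b), on each of the intervals $[0,R_+]$ and $[-R_-,0]$,
$$|y_+-\max A_0|\le\vartheta\kappa,\qquad |y_--\min A_0|\le\vartheta\kappa. \tag{7}$$

*Even $k$.* The function $A_0$ is convex and vanishes at $0$, so it is nonnegative on one of the two intervals. By (7), $y_-\ge-\vartheta\kappa$, and hence $y_+\ge(1-\vartheta)\kappa$. A convex function attains its maximum at an endpoint. So (7) shows that both $A(R_+)$ and $A(-R_-)$ are at least $(1-3\vartheta)\kappa$. By (3) and Lemma 4(a),
$$\int_0^{b_+}\frac xq\,dx=y^-(b_+)-y_-\ge A(R_+)-(p+q)(b_+)\ge\frac\kappa2 .$$
Cauchy–Schwarz gives $I_c\ge\kappa^2/10$. The same argument on the lower left arc gives $I_e\ge\kappa^2/10$.

*Odd $k$.* Now $A_0$ is odd, and convex on $[0,\infty)$. By reflection, assume $R_+\ge R_-$. The function
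$$\varphi(R)=\max_{[-R,0]}A_0=-\min_{[0,R]}A_0$$
is nondecreasing. By (7),
$$y_+\le\varphi(R_-)+\vartheta\kappa\le\varphi(R_+)+\vartheta\kappa\le-y_-+2\vartheta\kappa .$$
Thus $-y_-\ge(1/2-\vartheta)\kappa$.

Apply (7) to the minimum on $[-R_-,0]$, which equals $-\max\{0,A_0(R_-)\}$. This gives $A_0(R_-)\ge\kappa/3$, and then $A_0(R_+)\ge\kappa/3$ by convexity. For $0\le x\le b_+$, (3) and convexity give
$$p(x)\ge A(R_+)-A(x)\ge(1-x/R_+)A_0(R_+)-2\vartheta\kappa\ge\eta\kappa/4 .$$
Likewise $q(x)\ge A(x)-A(-R_-)\ge\eta\kappa/4$ on $[-b_-,0]$. Hence $I_e\le16/(\eta\kappa)^2\le1$. By Lemma 4(b), $\gamma$ is not neutral. ∎

### A.5 Completion of the Proof

*Proof of Theorem 3.* Call an interval of orbits *flat* if $\operatorname{osc}\Lambda\le e^{-t}$ on it. Single orbits are flat. For (i), we cover the neutral orbits by flat intervals.

We use the continuous increasing parameter $S=\log(R_+R_-)$, and return to unscaled variables. Two facts about $S$ are needed. First, by Lemma 4(a), orbits with $\kappa\ge\kappa_0$ satisfy
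$$2\log\ell-\log(4d^2)\le S\le2\log\ell. \tag{8}$$
Second, if $\tilde\gamma$ lies inside $\gamma$ and $S-\tilde S\le\eta$, then $\tilde R_\pm\ge e^{-\eta}R_\pm\ge R_\pm-\eta\ell$. This is the condition on the amplitudes in Lemma 4(c).

*Small widths.* The orbits with $m(\ell)\le\delta/d^2$ form an interval. It is flat by Lemma 1(d). If $F=0$, this interval contains every orbit, so we may now assume $F\ne0$.

*Dominated widths.* For odd $k$, no neutral orbit has width in $W_k$. Let $k$ be even with $W_k$ nonempty, and put $\ell_*=\min W_k$. Divide the $S$-axis into closed cells of length $\eta$, numbered $j=0,1,\dots$ and starting at $2\log\ell_*-\log(4d^2)$.

By (8), every orbit with width in $W_k$ lies in one of these cells, and in cell $j$ it has $\ell\ge\ell_*e^{j\eta/2}/(2d)$. By Lemma 5, its aspect ratio satisfies
$$\kappa\ge2^{-d-3}\,\Xi\,\ell/\ell_*\ge2^{-d-4}d^{-1}\,\Xi\,e^{j\eta/2}.$$
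Lemmas 5 and 4(c) apply to any two such orbits in the same cell. Summing over the cells, the oscillation of $\Lambda$ on all orbits with width in $W_k$ is at most
$$\delta\,2^{d+4}d\,\Xi^{-1}\sum_{j\ge0}e^{-j\eta/2}\le\delta.$$
These orbits therefore form a single flat interval.

*Remaining widths.* At any other width, either $\delta/d^2\le m(\ell)\le\Xi$, or two nonzero terms $|c_j|\ell^{j-1}$ have ratio in $[\Xi^{-1},\Xi]$. Since $m(\theta\ell)\ge\theta m(\ell)$ for $\theta\ge1$, these widths lie in at most $d^2$ compact intervals, each of logarithmic length at most $C(d+t)$. Fix one such interval, and consider the neutral orbits with width in it.

Those with $\kappa\le\kappa_0$ have $c\ell^2/(d^4\kappa_0)^2\le\sigma\le\kappa_0\ell^2$, by Lemma 1. Their values of $\log\sigma$ therefore lie in $C(d+t)/\varepsilon$ cells of length $\varepsilon$. By Lemma 3, a cell containing such an orbit either is flat or contains at most $5t$ neutral orbits.

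Those with $\kappa\ge\kappa_0$ lie in $C(d+t)/\eta$ closed $S$-cells of length $\eta$, by (8). In each occupied cell there is an outermost such orbit $\gamma$, by the compactness in Lemma 2. By Lemma 4(b) and (c), the interval formed by $\gamma$ and the orbits of that cell inside $\gamma$ is flat.

Altogether we have used $M\le(dt)^C$ flat intervals. This proves (i).

For (ii), remove the flat intervals from $(0,R^*)$. What remains is a union of at most $M+1$ intervals. On each of them $\Lambda'\ne0$, so $\Lambda$ is strictly monotone. Enclose the image of each flat interval in a closed interval of length $e^{-t}$. Do the same for each finite endpoint of the images of the monotone pieces. Let $\mathcal E$ be the union of these at most $3M+2$ intervals.

If $\lambda\notin\mathcal E$, every solution of $\Lambda(R)=\lambda$ lies on a monotone piece, and so corresponds to a hyperbolic limit cycle. Thus $N(\lambda)$ is the number of monotone pieces whose image contains $\lambda$. This number is at most $M+1$, and it is locally constant off $\mathcal E$. Enlarging $C_*$ completes the proof. ∎
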